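\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\M}{\mathbb{M}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\sy}[1]{\mathsf{#1}}
\newcommand{\lcp}{\le_{\mathrm{CP}}}
\newcommand{\Esq}{E_{\mathrm{sq}}}
\newcommand{\one}{\mathbf{1}}

\title[Eventually entanglement breaking maps]{Eventually entanglement breaking maps: a characterization without unitality and a logarithmic bound on the index}
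\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize all eventually entanglement breaking completely positive maps on the $d\times d$ matrices, assuming neither unitality nor trace preservation. They are exactly the eventually $2$-copositive maps, and they are recognized by a commutation property of their generalized eigenvectors. We also make the passage from positive partial transpose (PPT) to entanglement breaking (EB) quantitative: every composition of $O(\log d)$ PPT maps is EB. Hence the EB index of a completely positive map exceeds its PPT index by a factor of at most $O(\log d)$. Earlier bounds were linear in $d$. One ingredient is that two successive PPT channels contract squashed entanglement by the factor $4/5$, in every dimension. An elementary example shows that the factor $O(\log d)$ cannot be replaced by $\log_2\log_2 d-1$.
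\end{abstract}

\maketitle

\section{Introduction}

A completely positive (CP) map $\tau$ on the matrix algebra $\M_d$ is \emph{entanglement breaking} (EB) if its Choi matrix is separable, and \emph{eventually EB} if some power of it is EB. We write $n_{\mathrm{EB}}(\tau)$ and $n_{\mathrm{PPT}}(\tau)$ for the least $n\ge1$ such that $\tau^n$ is EB, respectively has positive partial transpose (PPT). This paper is about two questions: when is $n_{\mathrm{EB}}(\tau)$ finite, and how large is it?

Rahaman, Jaques and Paulsen \cite{RJP} proved that $n_{\mathrm{EB}}$ is finite for unital PPT channels. Hanson, Rouz\'e and Stilck Fran\c ca \cite{HRS} replaced unitality by a faithful invariant state, and Park \cite{Park} treated all PPT maps, so that eventually PPT and eventually EB are the same property. For \emph{unital channels}, Bhat, Dey and Saha \cite{BDS} answered the first question completely. Such a channel is eventually EB if and only if it is eventually $2$-copositive, if and only if each eigenvector with non-zero eigenvalue commutes with each peripheral eigenvector. Without unitality, this commutation condition is neither necessary nor sufficient (Example \ref{eg:fail}).

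On the second question, the PPT-squared conjecture predicted that any two PPT maps compose to an EB map. It was refuted in \cite{OAI}, and Correia and Faisal \cite{CF} showed that no number of PPT maps suffices in all dimensions. The best general upper bounds on the index of a PPT channel that we found in the literature are linear in $d$. They are $2(d-1)$, due to Turturean and Bao and to Liu and Qiao, and $2d-3$, due to Henry; see the account in \cite[Section I]{CF}.

Our main result (Theorem \ref{thm:main}) addresses both questions for an arbitrary CP map. Call a projection $P$ \emph{periodic} if $\tau^{d!}$ leaves $P\M_dP$ invariant. We prove that
\[
\text{eventually EB}\iff\text{eventually PPT}\iff\text{eventually $2$-copositive},
\]
and that these properties hold exactly when the following is true: whenever $X$ lies in the span of the generalized eigenvectors with non-zero eigenvalues and $P$ is a periodic projection with $P^\perp XP^\perp=0$, the matrix $X$ commutes with $P$. In that case
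\[
n_{\mathrm{PPT}}(\tau)\le n_{\mathrm{EB}}(\tau)\le C\log d\cdot n_{\mathrm{PPT}}(\tau),
\]
where $C$ is an absolute constant. This estimate is new for unital channels as well. It follows from a statement about maps that need not be equal. Let $N(d)$ be the least $n$ such that every composition of $n$ PPT maps on $\M_d$ is EB. We show (Theorems \ref{thm:log} and \ref{thm:lower}) that
\begin{equation}\label{eq:bounds}
\log\log d-1<N(d)\le C\log d\qquad(d\ge8).
\end{equation}
Here and below, $\log$ has base $2$.

The qualitative part rests on a version, for several blocks, of the splitting used by Park \cite{Park}. Most of the work goes into the upper bound in \eqref{eq:bounds}, which has three steps.

First, we show that two PPT channels in succession contract squashed entanglement. This uses the freedom to transpose the intermediate system, an idea from the study of secret key in \cite{BCHW,OAI,DBH}. It follows that a composition of $O(\log d)$ PPT maps is polynomially close to the EB cone. Closeness is not enough, since the composition may lie near the boundary of that cone.

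Second, we show that PPT maps satisfy a relative form of the Riesz decomposition property. With it we place an EB map between a long composition $\theta$ and $d^{40}\theta$, and we cut $\theta$ into pieces dominated by maps with one-dimensional range.

Third, we apply the approximation between each pair of such pieces. The error is then small \emph{relative to the composition itself}, and an algebraic identity absorbs it.

We do not close the gap in \eqref{eq:bounds}, and we do not optimize $C$. The implication from eventually $2$-copositive to eventually EB is proved without a rate.

Section \ref{sec:prelim} fixes notation. Sections \ref{sec:sq}, \ref{sec:riesz} and \ref{sec:env} prove the upper bound in \eqref{eq:bounds}. Sections \ref{sec:disc} and \ref{sec:cont} contain the characterizations in discrete and continuous time. The examples, including the lower bound, are in Section \ref{sec:eg}.

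\section{Preliminaries}\label{sec:prelim}

All spaces are finite-dimensional and $d\ge2$. We write $T(X)=X^t$, $\Ad_V(X)=VXV^*$ and $P^\perp=I-P$. Composition of maps is written as a product, and $\varphi^*$ is the Hilbert--Schmidt dual of $\varphi$. A \emph{channel} is a trace-preserving CP map. A map $\varphi$ is \emph{PPT} if $\varphi$ and $\varphi T$ are CP, and \emph{$2$-copositive} if $\varphi T$ is $2$-positive. Both properties survive composition with CP maps. We write $\varphi\le\psi$ if $\psi-\varphi$ is a positive map, and $\varphi\lcp\psi$ if it is CP.

The Choi matrix of $\varphi$ is $\J(\varphi)=\sum_{i,j}\varphi(|e_i\ra\la e_j|)\otimes|e_i\ra\la e_j|$. For Hermitian $\rho,H$ we put
\[
\varphi[\rho,H]=\Tr(H\varphi(\rho))=\Tr\big(\J(\varphi)(H\otimes\rho^t)\big).
\]
A \emph{positive functional} on maps is one of the form $g(\varphi)=\Tr(G\J(\varphi))$ with $G\ge0$.

\begin{defn}
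A \emph{product map} is a map $\pi_{A,B}(X)=\Tr(AX)B$ with $A,B\ge0$.
\end{defn}

The EB maps are the finite sums of product maps \cite{HSR}. They form a closed convex cone, and by Carath\'eodory's theorem $d^4$ summands suffice. For positive maps $\alpha,\beta$ we have $\alpha\pi_{A,B}\beta=\pi_{\beta^*(A),\alpha(B)}$. Thus \emph{an EB map composed with a positive map, on either side, is EB}.

Let $\rho,H>0$. The substitution $\varphi\mapsto\Ad_{H^{1/2}}\varphi\Ad_{\rho^{1/2}}$ is a bijection of the CP cone and of the EB cone. It turns $\varphi$ into a map whose Choi matrix has trace $\varphi[\rho,H]$, and it turns $\pi_{\rho^{-1},H^{-1}}$ into the map with Choi matrix $I$. In particular,
\begin{equation}\label{eq:trace}
\varphi\lcp\varphi[\rho,H]\,\pi_{\rho^{-1},H^{-1}}\qquad\text{for every CP map }\varphi.
\end{equation}

\begin{defn}
A \emph{chain of length $n$} on $\M_d$ is a composition of $n$ PPT maps on $\M_d$. It is \emph{strict} if each factor has a positive definite Choi matrix.
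\end{defn}

Every chain is a limit of strict chains of the same length. A strict chain and its dual send non-zero positive matrices to positive definite ones. We say that a statement holds \emph{for chains of length $O(f)$} if there is an absolute constant $c$ such that it holds for all chains of length at least $cf$. We shall use the identity
\begin{equation}\label{eq:tensor}
\J(\alpha\varphi\beta)=(\alpha\otimes T\beta^*T)(\J(\varphi)).
\end{equation}
If $\alpha,\beta$ are (strict) chains of length $n$ on $\M_d$, then $\alpha\otimes T\beta^*T$ is a (strict) chain of length $n$ on $\M_{d^2}$, because tensor products of PPT maps are PPT.

The \emph{squashed entanglement} \cite{CW} of a state $\omega$ on $\sy{RB}$ is $\Esq(\omega)=\frac12\inf I(\sy R:\sy B\,|\,\sy F)$, the infimum of the conditional mutual information being over all extensions of $\omega$ to a system $\sy{RBF}$. It is at most $\log\dim\sy B$. We need two known results. The second is a quantitative form of the faithfulness theorem of \cite{BCY}.

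\begin{thm}[Gurvits--Barnum \cite{GB}]\label{thm:GB}
If $Z\in\M_d\otimes\M_d$ is Hermitian and $\|Z\|_2\le1$, then $I+Z$ is separable.
\end{thm}

\begin{thm}[Li--Winter {\cite[Corollary 1]{LW}}]\label{thm:LW}
For every state $\omega$ on $\sy{RB}$ there is a separable state $\sigma$ with $\|\omega-\sigma\|_1\le3.1\,(\dim\sy B)\,\Esq(\omega)^{1/4}$.
\end{thm}

\section{Squashed entanglement along chains of PPT maps}\label{sec:sq}

The purpose of this section is to prove the following contraction property. It involves no dimension.

\begin{thm}\label{thm:sq}
Let $\theta=\varphi_2\varphi_1$ be a composition of two PPT channels, with input system $\sy A$ and output system $\sy B$. For every state $\omega$ on $\sy{RA}$,
\[
\Esq\big((\id\otimes\theta)(\omega)\big)\le\tfrac45\,\Esq(\omega).
\]
\end{thm}

The proof uses two lemmas. Fix a Stinespring isometry $V:\sy A\to\sy{BE}$ of $\theta$. Operators and maps are extended by the identity on the systems on which they do not act.

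\begin{lem}\label{lem:comm}
Let $\xi_0,\zeta_0$ be vectors in $\sy{GFA}$, and put $\xi=V\xi_0$, $\zeta=V\zeta_0$ and $\Pi=I-VV^*$. If $Y$ acts on $\sy{FB}$ and $W$ acts on $\sy{GB}$, then
\[
|\la\zeta,(WY-YW)\xi\ra|\le\|W^*\zeta\|\,\|\Pi Y\xi\|+\|W\xi\|\,\|\Pi Y^*\zeta\|.
\]
\end{lem}

\begin{proof}
The maps $\alpha=\varphi_1^*$, $\beta=\varphi_2^*$, $\alpha'=\alpha T$ and $\beta'=T\beta$ are unital and CP, and $\theta^*=\alpha\beta=\alpha'\beta'$. Transposition reverses products, and operators on $\sy F$ commute with operators on $\sy G$. Checking on elementary tensors, we get
\[
\alpha'\big(\beta'(Y)\beta'(W)\big)=\alpha\big(\beta(W)\beta(Y)\big).
\]
Put $\Gamma(S_1,S_2)=\alpha\big(\beta(S_1^*S_2)-\beta(S_1)^*\beta(S_2)\big)$, and define $\Gamma'$ in the same way from $\alpha',\beta'$. Then
\begin{equation}\label{eq:comm}
\theta^*(WY-YW)=\Gamma(W^*,Y)-\Gamma'(Y^*,W).
\end{equation}
If $V_1,V_2$ are Stinespring isometries of $\varphi_1,\varphi_2$, then $\Gamma(S_1,S_2)=L_{S_1}^*L_{S_2}$, where $L_S=(I-V_2V_2^*)SV_2V_1$. The Schwarz inequality for $\alpha$ gives
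\[
\Gamma(S,S)\le\theta^*(S^*S)-\theta^*(S)^*\theta^*(S)=V^*S^*\Pi SV.
\]
Hence $|\la\zeta_0,\Gamma(S_1,S_2)\xi_0\ra|\le\|\Pi S_1\zeta\|\,\|\Pi S_2\xi\|$. The same bound holds for $\Gamma'$. Inserting both bounds in \eqref{eq:comm} proves the lemma.
\end{proof}

\begin{lem}\label{lem:entropy}
Assume that $\J(\theta)>0$, and let $\rho,\sigma$ be positive definite states on $\sy{FA}$. For a subsystem $\sy S$ of $\sy{FBE}$, let $D_{\sy S}$ be the relative entropy of the marginals of $V\rho V^*$ and $V\sigma V^*$ on $\sy S$. Then
\[
D_{\sy{FBE}}-D_{\sy{FE}}\le4\,(D_{\sy{FBE}}-D_{\sy{FB}}).
\]
\end{lem}

\begin{proof}
We use the variational description of relative entropy from \cite{Kos}. For positive matrices $a,b$, let
\[
h(a,b)=\min_Z\big\{\Tr\big(a(I-Z)^*(I-Z)\big)+\Tr(bZZ^*)\big\}.
\]
If $a=\sum_ia_i|u_i\ra\la u_i|$ and $b=\sum_jb_j|v_j\ra\la v_j|$ are spectral decompositions, minimizing over each entry $\la v_j,Zu_i\ra$ gives $h(a,b)=\sum_{i,j}|\la v_j,u_i\ra|^2a_ib_j/(a_i+b_j)$, with $0/0=0$. So for states with $\operatorname{supp}a\subseteq\operatorname{supp}b$,
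\begin{equation}\label{eq:kosaki}
(\ln2)\,D(a\|b)=\int_0^\infty\Big(\frac1{1+t}-h(a,b/t)\Big)\frac{dt}t .
\end{equation}

Fix $t>0$. Let $\sy G$ be a copy of $\sy{FA}$, let $\xi_0,\zeta_0\in\sy{GFA}$ purify $\rho$ and $\sigma/t$, and put $\xi=V\xi_0$, $\zeta=V\zeta_0$. Regard $\sy{GFBE}\oplus\sy{GFBE}$ as a real Hilbert space, and set
\[
\mathcal H_{\sy S}=\{(Z\xi,Z^*\zeta):Z\text{ acts on }\sy S\},\qquad h_{\sy S}=\operatorname{dist}\big((\xi,0),\mathcal H_{\sy S}\big)^2 .
\]
Then $h_{\sy S}$ is the value of $h$ at the marginals of $V\rho V^*$ and $V\sigma V^*/t$ on $\sy S$. By \eqref{eq:kosaki}, it suffices to prove
\begin{equation}\label{eq:h}
h_{\sy{FE}}-h_{\sy{FBE}}\le4(h_{\sy{FB}}-h_{\sy{FBE}}).
\end{equation}

Let $z$ and $y=(Y\xi,Y^*\zeta)$ be the orthogonal projections of $(\xi,0)$ onto $\mathcal H_{\sy{FBE}}$ and $\mathcal H_{\sy{FB}}$, where $Y$ acts on $\sy{FB}$. By Pythagoras' theorem,
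\[
\|z-y\|^2=h_{\sy{FB}}-h_{\sy{FBE}},\qquad\operatorname{dist}(z,\mathcal H_{\sy{FE}})^2=h_{\sy{FE}}-h_{\sy{FBE}} .
\]
So \eqref{eq:h} follows from the triangle inequality once we show that
\begin{equation}\label{eq:mirror}
\operatorname{dist}(y,\mathcal H_{\sy{FE}})\le\|z-y\|.
\end{equation}
Replacing $Z$ by $VV^*ZVV^*$ increases neither $\|(I-Z)\xi\|$ nor $\|Z^*\zeta\|$. Thus both components of $z$ are annihilated by $\Pi$, and
\begin{equation}\label{eq:Pi}
\|\Pi Y\xi\|^2+\|\Pi Y^*\zeta\|^2\le\|z-y\|^2 .
\end{equation}

Let $(p,q)$ be a unit vector orthogonal to $\mathcal H_{\sy{FE}}$. Testing against $x$ and $ix$ gives
\begin{equation}\label{eq:orth}
\la p,x\xi\ra+\la\zeta,xq\ra=0\qquad\text{for all $x$ acting on }\sy{FE}.
\end{equation}
Since $\rho,\sigma,\J(\theta)>0$, the marginals of $\xi$ and $\zeta$ on $\sy{GB}$ are positive definite. Therefore the vectors $x\xi$ fill the whole space, and so do the vectors $x\zeta$. If $x\xi=0$, then \eqref{eq:orth} gives $\la\zeta,x'xq\ra=0$ for every $x'$ on $\sy{FE}$, whence $xq=0$. So $Wx\xi=-xq$ defines an operator $W$. It commutes with all operators on $\sy{FE}$, and hence acts on $\sy{GB}$. We have $q=-W\xi$, and $p=W^*\zeta$ by \eqref{eq:orth}. The real inner product of $(p,q)$ with $y$ is therefore $\operatorname{Re}\la\zeta,(WY-YW)\xi\ra$. By Lemma \ref{lem:comm}, the Cauchy--Schwarz inequality and \eqref{eq:Pi}, it is at most $\|z-y\|$. This proves \eqref{eq:mirror}.
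\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:sq}}]
Let $\omega_{\sy{RFA}}$ extend $\omega$. Suppose first that it and $\J(\theta)$ are positive definite. Apply Lemma \ref{lem:entropy}, with $\sy{RF}$ in place of $\sy F$, to $\omega_{\sy{RFA}}$ and $\omega_{\sy R}\otimes\omega_{\sy{FA}}$. The relative entropies are now mutual informations with $\sy R$, and the chain rule gives
\[
I(\sy R:\sy B\,|\,\sy{FE})+4\,I(\sy R:\sy B\,|\,\sy F)\le4\,I(\sy R:\sy A\,|\,\sy F).
\]
This inequality extends to the general case by continuity. Indeed, mixing $\varphi_2$ with the completely depolarizing channel makes $\J(\theta)$ positive definite, and the isometry $V$ built from the columns of $\J(\theta)^{1/2}$ depends continuously on $\theta$. The left side is at least $10\,\Esq((\id\otimes\theta)(\omega))$. Now take the infimum over extensions.
\end{proof}

We shall use the theorem in the following form.

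\begin{cor}\label{cor:approx}
Let $0<\varepsilon<1$. For chains $\theta$ of length $O(\log(d/\varepsilon))$ on $\M_d$ and all $\rho,H>0$, the map $\theta+\varepsilon\,\theta[\rho,H]\,\pi_{\rho^{-1},H^{-1}}$ is EB.
\end{cor}

\begin{proof}
We may assume that $\theta=\varphi_n\cdots\varphi_1$ is strict and that $\theta[\rho,H]=1$. Put $H_n=H$ and $H_{k-1}=\varphi_k^*(H_k)$. The maps $\psi_k=\Ad_{H_k^{1/2}}\varphi_k\Ad_{H_{k-1}^{-1/2}}$ are PPT channels, and
\[
\Ad_{H^{1/2}}\theta\Ad_{\rho^{1/2}}=\psi_n\cdots\psi_1\Ad_{H_0^{1/2}\rho^{1/2}} .
\]
The Choi matrix $\omega$ of this map is a state, obtained by applying $\psi_n\cdots\psi_1$ to one half of a pure state. By Theorem \ref{thm:sq}, $\Esq(\omega)\le(4/5)^{\lfloor n/2\rfloor}\log d$. If $n\ge c\log(d/\varepsilon)$ with $c$ large enough, Theorem \ref{thm:LW} gives a separable $\sigma$ with $\|\omega-\sigma\|_2\le\varepsilon$. Then $\omega+\varepsilon I=\sigma+(\varepsilon I+\omega-\sigma)$ is separable by Theorem \ref{thm:GB}. Undoing the substitution gives the claim.
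\end{proof}

\section{Riesz decomposition along chains of PPT maps}\label{sec:riesz}

If a non-negative function on a finite set is dominated by several sums, then a multiple of its restriction to one point lies below one term of each sum. The next theorem is a substitute for this observation in the output of a chain. The loss does not depend on the number $m$ of sums.

\begin{thm}\label{thm:select}
The following holds for strict chains $\theta$ of length $O(\log(dm))$ on $\M_d$. Let $X,G,A_{js}\ge0$ satisfy $X\le\sum_{s=1}^dA_{js}$ for $1\le j\le m$. Then there are $Y\ge0$ and indices $s(1),\dots,s(m)$ such that
\[
Y\le\theta(A_{j,s(j)})\quad\text{for all }j,\qquad\Tr(GY)\ge d^{-6}\Tr(G\theta(X)).
\]
\end{thm}

We prepare the proof with two lemmas. The first combines two known facts: the duality between joint measurability and the CHSH inequality \cite{WPF}, and the validity of that inequality in PPT states \cite{WW}. We include the argument.

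\begin{lem}\label{lem:riesz}
Let $\varphi$ be PPT, let $A,B\ge0$, and let $0\le X\le A+B$. Then $\varphi(X)=Y+Z$ with $0\le Y\le\varphi(A)$ and $0\le Z\le\varphi(B)$.
\end{lem}

\begin{proof}
The sums $Y+Z$ in question form a compact convex set. For Hermitian $H$, semidefinite duality gives
\[
\max\{\Tr(HY):0\le Y\le\varphi(A)\}=\inf\{\varphi[A,H_1]:H_1\ge0,\ H_1\ge H\},
\]
the second program being strictly feasible. By the separation theorem, it is enough to show that
\[
\delta:=\varphi[A,H_1]+\varphi[B,H_2]-\varphi[X,H]\ge0
\]
whenever $H_1,H_2\ge0$ and $H_1,H_2\ge H$.

Put $S=A+B$ and $R=H_1+H_2-H$, so that $0\le H_j\le R$. There are Hermitian contractions $u_j,v_j$ with
\[
A-B=S^{1/2}u_1^tS^{1/2},\qquad2X-S=S^{1/2}u_2^tS^{1/2},\qquad2H_j-R=R^{1/2}v_jR^{1/2}.
\]
Let $\omega=\J(\Ad_{R^{1/2}}\varphi\Ad_{S^{1/2}})$ and $\mathcal B=(v_1+v_2)\otimes u_2-(v_1-v_2)\otimes u_1$. Expanding gives $4\delta=2\Tr\omega-\Tr(\omega\mathcal B)$. To bound $\Tr(\omega\mathcal B)$ we may pass to extreme points and assume $u_j^2=v_j^2=I$. Then $\mathcal B^2=4I-[v_1,v_2]\otimes[u_1,u_2]$. Let a prime denote transposition of the second factor. The same formula for $\mathcal B'$ shows that $\mathcal B^2+((\mathcal B')^2)'=8I$. Since $\omega,\omega'\ge0$ and $\Tr(\omega\mathcal B)=\Tr(\omega'\mathcal B')$, the Cauchy--Schwarz inequality gives
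\[
2\,(\Tr(\omega\mathcal B))^2\le(\Tr\omega)\big(\Tr(\omega\mathcal B^2)+\Tr(\omega'(\mathcal B')^2)\big)=8(\Tr\omega)^2 .
\]
Hence $\delta\ge0$.
\end{proof}

\begin{lem}\label{lem:multi}
Let $\theta$ be a chain of length at least $\lceil\log m\rceil+1$, and let $X,A_j,B_j\ge0$ for $1\le j\le m$.
\begin{enumerate}
\item If $X\le\sum_jA_j$, then $\theta(X)=\sum_jY_j$ with $0\le Y_j\le\theta(A_j)$.
\item If $X\le A_j+B_j$ for every $j$, then there is $Y\ge0$ with $Y\le\theta(A_j)$ for every $j$ and $0\le\theta(X)-Y\le\sum_j\theta(B_j)$.
\end{enumerate}
\end{lem}

\begin{proof}
Both conclusions persist when further positive maps are applied. For (1), divide the $A_j$ into two groups of size at most $\lceil m/2\rceil$, apply Lemma \ref{lem:riesz} to the first factor of $\theta$, and repeat within each group.

For (2), the case $m=1$ is Lemma \ref{lem:riesz}. Otherwise write $\theta=\varphi\theta_0$ with $\varphi$ the last factor, and divide the indices into two groups as before. By induction, $\theta_0$ provides matrices $Y_1,Y_2$ for the two groups. With $X_0=\theta_0(X)$ we have $Y_1\le Y_2+(X_0-Y_2)$. Lemma \ref{lem:riesz} gives $\varphi(Y_1)=Y+Z$ with $0\le Y\le\varphi(Y_2)$ and $0\le Z\le\varphi(X_0-Y_2)$. Thus $Y$ lies below both $\varphi(Y_1)$ and $\varphi(Y_2)$, and
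\[
0\le\theta(X)-Y=\varphi(X_0-Y_1)+Z\le\sum_j\theta(B_j).\qedhere
\]
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:select}}]
We may assume $X,G\ne0$, and then $\Tr(G\theta(X))=1$. Put $\varepsilon=1/(2md^7)$. Write $\theta=\theta_3\theta_2\theta_1$, with each part long enough for the use made of it below. Let $\rho=\theta_1(X)$ and $H=\theta_3^*(G)$; both are positive definite. By Lemma \ref{lem:multi}(1), for each $j$ we have $\rho=\sum_{s=1}^d\rho_{js}$ with $0\le\rho_{js}\le\theta_1(A_{js})$.

By Corollary \ref{cor:approx}, $\theta_2+\varepsilon\pi_{\rho^{-1},H^{-1}}$ is a sum of at most $d^4$ product maps. One of them, $\pi$, satisfies $\pi[\rho,H]\ge d^{-4}$. Put $Z=\pi(\rho)/d$. The range of $\pi$ is one-dimensional, so for each $j$ there is $s(j)$ with $Z\le\pi(\rho_{j,s(j)})$. As $\Tr(\rho^{-1}\rho_{js})\le d$, we obtain
\[
Z\le\theta_2\theta_1(A_{j,s(j)})+\varepsilon dH^{-1}\qquad(1\le j\le m).
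\]
Lemma \ref{lem:multi}(2), applied to $\theta_3$, gives $Y\ge0$ with $Y\le\theta(A_{j,s(j)})$ for all $j$ and $\theta_3(Z)-Y\le m\varepsilon d\,\theta_3(H^{-1})$. Therefore
\[
\Tr(GY)\ge\Tr(HZ)-m\varepsilon d^2\ge\tfrac12d^{-5}\ge d^{-6}.\qedhere
\]
\end{proof}

\section{Entanglement breaking maps around a chain of PPT maps}\label{sec:env}

We now prove the upper bound on $N(d)$. It is deduced from the following structure theorem. Throughout the section, $K=d^{40}$.

\begin{thm}\label{thm:env}
For strict chains $\theta$ of length $O(\log d)$ on $\M_d$, there are finitely many CP maps $\theta_s$ and product maps $\pi_s=\pi_{A_s,B_s}$ with $A_s,B_s>0$ such that
\[
\theta=\sum_s\theta_s,\qquad\theta_s\lcp\pi_s,\qquad\sum_s\pi_s\le K\theta .
\]
\end{thm}

A product map satisfies $\pi[\rho,H']\,\pi[\rho',H]=\pi[\rho,H]\,\pi[\rho',H']$. The first lemma extracts from a chain a CP map obeying a weak form of this identity. The second turns that map into a product map.

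\begin{lem}\label{lem:swap}
The following holds for strict chains $\alpha,\beta$ of equal length $O(\log(dm))$. Let $\varphi$ be CP, let $g$ be a positive functional, and let $\rho_i,H_i>0$ for $1\le i\le m$. Then there is a CP map $\psi$ with $g(\psi)\ge d^{-12}g(\alpha\varphi\beta)$ and
\[
\psi[\rho_i,H_j]\,\psi[\rho_j,H_i]\le d^4\,(\alpha\varphi\beta)[\rho_i,H_i]\,(\alpha\varphi\beta)[\rho_j,H_j]\qquad\text{for all }i,j.
\]
\end{lem}

\begin{proof}
We first claim that for any $\rho,\rho',H,H'>0$ there are $d^2$ product maps $\pi_s$ with
\[
\varphi\lcp d^2\sum_s\pi_s,\qquad\pi_s[\rho,H]\le\varphi[\rho,H],\qquad\pi_s[\rho',H']\le\varphi[\rho',H'].
\]
Two positive definite matrices are simultaneously diagonalizable by a congruence. After composing $\varphi$ on both sides with invertible maps of the form $\Ad_V$, we may therefore assume that all four matrices are diagonal. Let $\J(\pi_s)$ retain the $s$-th diagonal entry of $\J(\varphi)$ and be zero elsewhere. The last two inequalities are then clear. The first holds because a positive matrix of size $d^2$ is at most $d^2$ times its diagonal part.

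Apply the claim to $\beta(\rho_i),\beta(\rho_j),\alpha^*(H_i),\alpha^*(H_j)$ for every pair $(i,j)$. This dominates $\J(\varphi)$ by $m^2$ sums of $d^2$ terms each. Now apply Theorem \ref{thm:select} to the chain \eqref{eq:tensor} on $\M_{d^2}$. It yields a CP map $\psi$ with $g(\psi)\ge d^{-12}g(\alpha\varphi\beta)$ such that, for each $(i,j)$, we have $\psi\lcp d^2\alpha\pi_s\beta$ for one of the corresponding maps $\pi_s$. Since $\pi=\alpha\pi_s\beta$ is a product map,
\[
\psi[\rho_i,H_j]\,\psi[\rho_j,H_i]\le d^4\,\pi[\rho_i,H_j]\,\pi[\rho_j,H_i]=d^4\,\pi[\rho_i,H_i]\,\pi[\rho_j,H_j].
\]
The choice of $\pi_s$ finishes the proof.
\end{proof}

\begin{lem}\label{lem:product}
The following holds for strict chains $\theta$ of length $O(\log(dm))$. Let $g$ be a positive functional, and let $\rho_i,H_i>0$ for $1\le i\le m$. Then there is a product map $\pi$ with
\[
g(\pi)\ge d^{-30}m^{-2}g(\theta),\qquad\pi[\rho_i,H_i]\le\theta[\rho_i,H_i]\quad\text{for all }i.
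\]
\end{lem}

\begin{proof}
Write $\theta=\alpha_2\alpha_1\varphi\beta_1\beta_2$, and put $p_i=\theta[\rho_i,H_i]>0$. We use Lemma \ref{lem:swap} twice. Applied to $\alpha_1,\varphi,\beta_1$, the functional $g(\alpha_2\,\cdot\,\beta_2)$ and the pairs $(\beta_2(\rho_i),\alpha_2^*(H_i))$, it gives a CP map $\psi_1$. Applied to $\alpha_2,\psi_1,\beta_2$, the functional $g$ and all $m^2$ pairs $(\rho_i,H_k)$, it gives a CP map $\psi_2$. Put $b_{ij}=(\alpha_2\psi_1\beta_2)[\rho_i,H_j]$ and $c_{ij}=\psi_2[\rho_i,H_j]$. Then
\[
g(\psi_2)\ge d^{-24}g(\theta),\qquad b_{ij}b_{ji}\le d^4p_ip_j,\qquad c_{il}c_{jk}\le d^4b_{ik}b_{jl}.
\]

A cyclic permutation of a set $S\subseteq\{1,\dots,m\}$ is a product $\iota\kappa$ of two permutations of $S$ with $\iota^2=\kappa^2=\id$, since a rotation is a product of two reflections. In the last inequality take $j=\kappa(i)$, $k=\iota(i)$ and $l=\iota\kappa(i)$, multiply over $i\in S$, and take square roots. Do the same in the middle inequality with $j=\iota(i)$. This gives
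\[
\prod_{i\in S}c_{i,\iota\kappa(i)}\le d^{2|S|}\prod_{i\in S}b_{i,\iota(i)}\le d^{4|S|}\prod_{i\in S}p_i .
\]
So the weights $w_{ij}=c_{ij}/(d^4p_j)$ have product at most $1$ along every directed cycle, loops included.

We now construct a potential, as is done for cyclically monotone sets in \cite[\S24]{Roc}. Let $x_i\in[1,\infty)$ be the largest product of weights along a walk starting at $i$, the empty walk counting as $1$. Then $x_i\ge w_{ij}x_j$. With $y_j=p_j/x_j$ this reads $c_{ij}\le d^4x_iy_j$. Put
\[
\rho=\sum_i\rho_i/x_i,\qquad H=\sum_jH_j/y_j,\qquad\pi=d^{-2}\pi_{\rho^{-1},H^{-1}} .
\]
Since $\rho_i\le x_i\rho$ and $H_i\le y_iH$, we have $\pi[\rho_i,H_i]\le x_iy_i=p_i$. Also $\psi_2[\rho,H]\le d^4m^2$, so $\psi_2\lcp d^6m^2\pi$ by \eqref{eq:trace}. Applying $g$ gives the remaining inequality.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:env}}]
Write $\theta=\alpha\theta_0\beta$, where $\alpha,\beta$ have length $\lceil4\log d\rceil+1$ and Lemma \ref{lem:product} applies to $\theta_0$ with $m=d^4+1\le d^5$. Let $\mathcal K$ be the compact convex set of EB maps $\eta$ with $\eta\le\theta_0$.

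Fix a positive functional $g$. For $\rho,H>0$, consider the set of EB maps $\eta$ with $g(\eta)\ge g(\theta_0)/K$ and $\eta[\rho,H]\le\theta_0[\rho,H]$. These are compact convex sets in a real vector space of dimension $d^4$, and any $d^4+1$ of them meet by Lemma \ref{lem:product}. By Helly's theorem they have a common point. Thus for every positive functional $g$ there is $\eta\in\mathcal K$ with $g(K\eta)\ge g(\theta_0)$.

It follows that $\theta_0$ belongs to the closed convex set $\{K\eta-\psi:\eta\in\mathcal K,\ \psi\text{ CP}\}$, because a functional bounded above on this set must be positive. Hence there are at most $d^4$ non-zero product maps $\pi_s'$ with
\[
\theta_0\lcp\sum_s\pi_s'\le K\theta_0 .
\]
Put $\pi_s=\alpha\pi_s'\beta$. Then $\sum_s\pi_s\le K\theta$, and strictness gives $A_s,B_s>0$. Lemma \ref{lem:multi}(1), applied to the chain \eqref{eq:tensor}, provides the maps $\theta_s$.
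\end{proof}

\begin{thm}\label{thm:log}
There is an absolute constant $C$ such that $N(d)\le C\log d$ for all $d\ge2$. In particular, every composition of at least $C\log d$ PPT maps on $\M_d$ is EB.
\end{thm}

\begin{proof}
Since the EB cone is closed, it suffices to treat a strict chain $\theta_4\theta_3\theta_2\theta_1$ in which Theorem \ref{thm:env} applies to $\theta_1,\theta_3,\theta_4$, and Corollary \ref{cor:approx} applies to $\theta_2$ with $\varepsilon=d^{-2}K^{-3}$. This requires total length $O(\log d)$. For $k=1,3,4$, let $\theta_{k,s}$ and $\pi_{k,s}$ be given by Theorem \ref{thm:env}, and put $\eta_k=\sum_s\pi_{k,s}$. Then $\eta_k$ is EB and $\theta_k\le\eta_k\le K\theta_k$.

Write $\pi_{1,s}=\pi_{A_s,\rho_s}$ and $\pi_{3,t}=\pi_{H_t,B_t}$, and put
\[
\Delta_{st}=\varepsilon\,\theta_2[\rho_s,H_t]\;\theta_{3,t}\,\pi_{\rho_s^{-1},H_t^{-1}}\,\theta_{1,s}.
\]
This is a product map, and $\theta_{3,t}\theta_2\theta_{1,s}+\Delta_{st}$ is EB by Corollary \ref{cor:approx}. Replacing $\theta_{3,t}$ and $\theta_{1,s}$ by the product maps that dominate them gives
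\[
\Delta_{st}\le\varepsilon d^2\,\theta_2[\rho_s,H_t]\,\pi_{A_s,B_t}=\varepsilon d^2\,\pi_{3,t}\theta_2\pi_{1,s}.
\]
Let $\Theta=\theta_3\theta_2\theta_1$, $\Delta=\sum_{s,t}\Delta_{st}$ and $\Sigma=\Theta+\Delta$. Then $\Delta$ and $\Sigma$ are EB, and
\[
\Delta\le\varepsilon d^2\,\eta_3\theta_2\eta_1\le\varepsilon d^2K^2\,\Theta\le K^{-1}\Sigma .
\]
Finally,
\[
\theta_4\Theta=(\eta_4-\theta_4)\,\Delta+\eta_4\,(K^{-1}\Sigma-\Delta)+(\theta_4-K^{-1}\eta_4)\,\Sigma .
\]
Each of the three terms is a composition of an EB map and a positive map. So $\theta_4\Theta$ is EB.
\end{proof}

\section{Eventually EB maps in discrete time}\label{sec:disc}

In this section $\tau$ is an arbitrary CP map on $\M_d$, and $q=d!$. We say that $\tau$ has a property \emph{eventually} if $\tau^n$ has it for all large $n$. Put $\mathcal R(\tau)=\bigcap_n\operatorname{Range}(\tau^n)$. This is the span of the generalized eigenvectors with non-zero eigenvalues. It equals $\operatorname{Range}(\tau^n)$ for $n\ge d^2$, and $\tau$ is bijective on it.

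\begin{defn}
A projection $P$ is \emph{periodic} if $\tau^q(P\M_dP)\subseteq P\M_dP$, or equivalently if its range is invariant under the Kraus operators of $\tau^q$. A \emph{maximal flag} is a sequence $0=P_0<P_1<\dots<P_r=I$ of periodic projections that cannot be refined. With $Q_i=P_i-P_{i-1}$, its \emph{blocks} are the maps
\[
\tau_{ij}:Q_i\M_dQ_j\to Q_i\M_dQ_j,\qquad\tau_{ij}(X)=Q_i\tau^q(X)Q_j .
\]
\end{defn}

The Kraus operators of $\tau^q$ are block upper triangular with respect to such a flag. Hence
\begin{equation}\label{eq:blocks}
\tau_{ij}^n(X)=Q_i\tau^{qn}(X)Q_j\qquad(X\in Q_i\M_dQ_j).
\end{equation}
We call a CP map $\chi$ \emph{primitive} if $\lambda^{-n}\chi^n\to\pi_{A,B}$ for some $\lambda>0$ and $A,B>0$. A primitive map is irreducible, meaning that its Kraus operators have no common non-trivial invariant subspace. It is also eventually EB, since $\pi_{A,B}$ is an interior point of the EB cone by Theorem \ref{thm:GB}.

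\begin{lem}\label{lem:diag}
For a maximal flag and each $i$, either $Q_i$ has rank one or $\tau_{ii}$ is primitive. In particular, $\tau_{ii}$ is eventually EB.
\end{lem}

\begin{proof}
We recall the Perron--Frobenius theory of \cite{EHK}; see also \cite[Chapter 6]{Wolf}. Let $\chi$ be an irreducible CP map on $\M_k$ with $k\ge2$. After rescaling and a simultaneous similarity of its Kraus operators, $\chi$ is unital and has a faithful invariant state. Moreover, there are projections $R_1,\dots,R_p$ with sum $I$, where $p\le k$, such that each Kraus operator $L$ satisfies $LR_a=R_{a+1}L$ (indices modulo $p$), and $\chi^{pn}$ converges to an idempotent with range $\operatorname{span}\{R_a\}$. The limit preserves the faithful state, so $\chi^p$ is primitive on each $R_a\M_kR_a$.

Apply this to the factors of a composition series of $\C^d$ under the Kraus operators of $\tau$. Every period $p$ divides $q$. So $\C^d$ has a composition series under the Kraus operators of $\tau^q$ in which each factor is one-dimensional or primitive. A maximal flag is another composition series. By the Jordan--H\"older theorem its factors are the same up to order and simultaneous similarity, and similarity preserves primitivity.
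\end{proof}

We come to the main result. The equivalence of (1) and (2) is due to Park \cite{Park}, and for unital channels the equivalence of (1), (2) and (3) is due to Bhat, Dey and Saha \cite{BDS}.

\begin{thm}\label{thm:main}
For a CP map $\tau$ on $\M_d$, the following are equivalent:
\begin{enumerate}
\item $\tau$ is eventually EB;
\item $\tau$ is eventually PPT;
\item $\tau$ is eventually $2$-copositive;
\item if $P$ is a periodic projection and $X\in\mathcal R(\tau)$ satisfies $P^\perp XP^\perp=0$, then $X$ commutes with $P$;
\item for some (equivalently, every) maximal flag, the blocks $\tau_{ij}$ with $i\ne j$ are nilpotent.
\end{enumerate}
When they hold, with the absolute constant $C$ of Theorem \ref{thm:log},
\[
n_{\mathrm{PPT}}(\tau)\le n_{\mathrm{EB}}(\tau)\le C\log d\cdot n_{\mathrm{PPT}}(\tau).
\]
\end{thm}

\begin{proof}
EB maps are PPT, and PPT maps are $2$-copositive. This gives (1) $\Rightarrow$ (2) $\Rightarrow$ (3) and the first inequality. The second inequality is Theorem \ref{thm:log} applied to copies of $\tau^{n_{\mathrm{PPT}}(\tau)}$. For a periodic projection $P$, let $\mathcal N_P=\{X:P^\perp XP^\perp=0\}=P\M_d+\M_dP$. This space is invariant under $\tau^q$.

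\smallskip\noindent\textbf{(3) $\Rightarrow$ (4):}
Choose $n$ such that $\psi=\tau^{qn}$ is $2$-copositive. For $a\in\operatorname{Range}P$ and $b\in\C^d$,
\[
\begin{bmatrix}\psi(|b\ra\la b|)&\psi(|a\ra\la b|)\\ \psi(|b\ra\la a|)&\psi(|a\ra\la a|)\end{bmatrix}\ge0 .
\]
The lower right entry is supported on $P$, so $\psi(|a\ra\la b|)P^\perp=0$. The Kraus operators preserve the range of $P$, so also $P^\perp\psi(|a\ra\la b|)=0$. Taking adjoints and sums gives $\psi(\mathcal N_P)\subseteq P\M_dP$. The space $\mathcal R(\tau)\cap\mathcal N_P$ is invariant under $\psi$, and $\psi$ is injective on it. It therefore equals its image under $\psi$, and so lies in $P\M_dP$.

\smallskip\noindent\textbf{(4) $\Rightarrow$ (5), for every maximal flag:}
Let $i<j$ and $X\in Q_i\M_dQ_j$. Then $\tau^{qd^2}(X)\in\mathcal R(\tau)\cap\mathcal N_{P_i}$, so this matrix commutes with $P_i$. By \eqref{eq:blocks}, $\tau_{ij}^{d^2}=0$. The case $i>j$ follows by taking adjoints.

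\smallskip\noindent\textbf{(5), for some maximal flag, $\Rightarrow$ (1):}
The argument extends the two-block splitting of \cite[Section 3]{Park}. By Lemma \ref{lem:diag}, we can choose $n$ such that $\tau_{ij}^n=0$ for $i\ne j$ and every $\tau_{ii}^n$ is EB. Let $L_1,\dots,L_k$ be Kraus operators of $\psi=\tau^{qn}$. Let $W_i\subseteq\C^k$ be spanned by the vectors $(\la x,L_ay\ra)_{a=1}^k$ with $x,y\in\operatorname{Range}Q_i$. Since
\[
\sum_a\la x,L_ay\ra\overline{\la x',L_ay'\ra}=\la x,\psi(|y\ra\la y'|)x'\ra,
\]
the spaces $W_i$ are mutually orthogonal by \eqref{eq:blocks}. Passing to an orthonormal basis of $\C^k$ adapted to them, we obtain Kraus operators each of which has at most one non-zero diagonal block. Thus $\psi=\psi_1+\dots+\psi_r$, where the Kraus operators $L$ of $\psi_i$ are block upper triangular and satisfy $Q_jLQ_j=0$ for $j\ne i$.

A product of $r-i$ such operators has range inside that of $P_i$, and a product of $i-1$ of them annihilates the range of $P_{i-1}$. Also $P_{i-1}^\perp LP_i=Q_iLQ_i$. Consequently
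\[
\psi_i^r=\psi_i^{i-1}\,(\tau_{ii}^n\Ad_{Q_i})\,\psi_i^{r-i},
\]
which is EB.

Now expand $\psi^{r^2}$ into words in $\psi_1,\dots,\psi_r$. For a non-zero word, insert $I=\sum_jQ_j$ before, between and after its Kraus operators, and pick a non-zero term. Read from input to output, the block index never increases. It can stay equal to $j$ only at the letter $\psi_j$. It decreases at most $r-1$ times, so it stays fixed at $r(r-1)+1$ or more steps. At least $r$ of these steps occur at a single value $j$, and they are consecutive. The word therefore contains $\psi_j^r$ and is EB. Hence $\psi^{r^2}$ is EB, and so are all higher powers of $\tau$.
\end{proof}

\section{Eventually EB maps in continuous time}\label{sec:cont}

Let $\tau_t=e^{t\mathcal L}$, $t\ge0$, be a semigroup of CP maps on $\M_d$. Let $t_{\mathrm{EB}}$ and $t_{\mathrm{PPT}}$ be the infima of the times at which $\tau_t$ is EB, respectively PPT. The link between primitivity and the eventual EB property of Markov semigroups goes back to \cite{HRS}, and $2$-copositivity was added for unital channels in \cite{BDS}. The time $t_{\mathrm{PPT}}$ serves in \cite{CDG} as a tractable substitute for $t_{\mathrm{EB}}$. The last assertion below shows that this loses at most a logarithmic factor.

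\begin{thm}
For a one-parameter semigroup of CP maps on $\M_d$, the following are equivalent:
\begin{enumerate}
\item $\tau_t$ is EB for all large $t$;
\item $\tau_t$ is PPT for all large $t$;
\item $\tau_t$ is $2$-copositive for all large $t$;
\item $\tau_1$ is primitive.
\end{enumerate}
When they hold, $t_{\mathrm{PPT}}\le t_{\mathrm{EB}}\le C\log d\cdot t_{\mathrm{PPT}}$.
\end{thm}

\begin{proof}
Each of (1), (2), (3) is equivalent to the corresponding eventual property of $\tau_1$. They are therefore equivalent by Theorem \ref{thm:main}, and they follow from (4).

Suppose that they hold. Since $\tau_1$ is invertible, $\mathcal R(\tau_1)=\M_d$. Condition (4) of Theorem \ref{thm:main} then leaves $0$ and $I$ as the only periodic projections. By Lemma \ref{lem:diag}, $\lambda^{-n}\tau_1^{qn}\to\pi_{A,B}$ for some $\lambda>0$ and $A,B>0$, where $q=d!$. The limit is an idempotent commuting with $\tau_1$, so $\tau_1(B)=\mu B$ with $\mu=\lambda^{1/q}$. It follows that $\mu^{-n}\tau_1^n\to\pi_{A,B}$, which is (4).

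Finally, if $t>t_{\mathrm{PPT}}$ then $\tau_t$ is PPT, so $\tau_{N(d)t}$ is EB. Theorem \ref{thm:log} gives the estimate.
\end{proof}

\section{Examples}\label{sec:eg}

We first show that the eigenvector criterion of \cite{BDS} has to be changed once unitality is dropped.

\begin{eg}\label{eg:fail}
Let $\sigma=\operatorname{diag}(1/3,2/3)$ and $\tau=\frac12\id+\frac12\pi_{I,\sigma}$ on $\M_2$. This channel is primitive, hence eventually EB. Yet its eigenvector $|e_1\ra\la e_2|$, with eigenvalue $1/2$, does not commute with the peripheral eigenvector $\sigma$.

On $\M_3$, let $R=|e_1\ra\la e_1|$ and consider the channel
\[
\tau(X)=\tfrac12R^\perp XR^\perp+\big(\Tr X-\tfrac12\Tr(R^\perp X)\big)R .
\]
Its peripheral eigenvectors are the multiples of $R$, and its whole range commutes with $R$. But $R^\perp\tau^n(X)R^\perp=2^{-n}R^\perp XR^\perp$, so no power is EB. Condition (4) of Theorem \ref{thm:main} fails for $P=R+|e_2\ra\la e_2|$ and $X=|e_2\ra\la e_3|$.
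\end{eg}

That $N(d)$ is unbounded was proved by Correia and Faisal \cite{CF}. The construction below gives an explicit rate. It borrows their device of repairing positivity by noise that respects given supports and leaves row sums unchanged.

\begin{thm}\label{thm:lower}
If $k\ge1$ and $d\ge2^{2^k+1}$, there is a PPT channel on $\M_d$ whose $k$-th power is not EB. Consequently $N(d)>\log\log d-1$ for $d\ge8$.
\end{thm}

For a finite set $\Omega$, let $\M_\Omega$ be the matrices indexed by $\Omega$, and let $\one$ denote the all-ones vector.

\begin{lem}\label{lem:pair}
Let $(U_s)_{s\in S}$ be a finite family of subsets of a finite set $\Omega$ such that any two points of $\Omega$, equal or not, lie in a common $U_s$. Let $\rho\in\M_\Omega$ be positive definite. Then there is a PPT map $\varphi:\M_S\to\M_\Omega$ such that $\varphi(|\one\ra\la\one|)=\rho$ and $\varphi(|e_s\ra\la e_s|)$ is supported on $\C^{U_s}$ for every $s$.
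\end{lem}

\begin{proof}
Write $\rho=\sum_sX_s$ with $X_s$ Hermitian and supported on $\C^{U_s}$. Put
\[
J_0=\sum_sX_s\otimes|e_s\ra\la e_s|,\qquad J_1=\sum_{i\in\Omega}\ \sum_{s,t:\,i\in U_s\cap U_t}|e_i\ra\la e_i|\otimes|e_s-e_t\ra\la e_s-e_t| .
\]
Both matrices are invariant under transposition of the second factor, and both are supported on $\operatorname{span}\{e_i\otimes e_s:i\in U_s\}$. In this subspace, the kernel of the positive matrix $J_1$ consists of the vectors $\sum_s\sum_{i\in U_s}x_i\,e_i\otimes e_s$ with $x\in\C^\Omega$. At such a vector the quadratic form of $J_0$ equals $\la x,\rho x\ra$, which is positive for $x\ne0$. Hence $J_0+\lambda J_1\ge0$ for large $\lambda$. The map with this Choi matrix has the required properties, because $\la e_s-e_t,\one\ra=0$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm:lower}}]
Let $n=2^k+1$. For $0\le j\le k$, let $\Omega_j$ consist of the subsets of $\{1,\dots,n\}$ of size $2^{k-j}$. We identify $\Omega_k$ with $\{1,\dots,n\}$. For $s\in\Omega_{j-1}$ put $U_s=\{u\in\Omega_j:u\subseteq s\}$. These sets satisfy the hypothesis of Lemma \ref{lem:pair}, which supplies PPT maps $\varphi_j:\M_{\Omega_{j-1}}\to\M_{\Omega_j}$ sending $|\one\ra\la\one|$ as close to $|\one\ra\la\one|$ as we wish. Choose them in the order $\varphi_k,\varphi_{k-1},\dots,\varphi_1$, using at each step the continuity of the maps already chosen. Then $\theta=\varphi_k\cdots\varphi_1$ can be made to send $|\one\ra\la\one|$ to a matrix $\sigma$ so close to $|\one\ra\la\one|\in\M_n$ that
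\begin{equation}\label{eq:witness}
\la\one,\sigma\one\ra>(n-1)\Tr\sigma .
\end{equation}

For each $s\in\Omega_0$, the matrix $\theta(|e_s\ra\la e_s|)$ is supported on the $n-1$ coordinates belonging to $s$. Suppose that $\theta$ is a sum of non-zero product maps $\pi_{A,B}$. Each $A$ has a positive diagonal entry, so each $B$ is supported on $n-1$ coordinates and satisfies $\la\one,B\one\ra\le(n-1)\Tr B$. This contradicts \eqref{eq:witness}. Thus $\theta$ is not EB.

Since $d\ge2^n$, we can embed the spaces $\C^{\Omega_j}$ orthogonally in $\C^d$ and find a unit vector $e$ orthogonal to all of them. Let $\Lambda=c\sum_j\varphi_j$, where $\varphi_j$ is applied to the diagonal block $\Omega_{j-1}$ of the input, and $c>0$ is so small that $\Lambda^*(I)\le I$. Then
\[
\tau=\Lambda+\pi_{I-\Lambda^*(I),\,|e\ra\la e|}
\]
is a PPT channel. Restricting the input of $\tau^k$ to $\Omega_0$ and compressing its output to $\Omega_k$ gives $c^k\theta$. So $\tau^k$ is not EB. For $d\ge8$ take $k=\lfloor\log(\log d-1)\rfloor$. Then $N(d)\ge k+1>\log\log d-1$.
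\end{proof}

\end{document}
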